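# Rectifiability and elliptic measure without connectivity: square Dini and Dahlberg–Kenig–Pipher coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a boundary set of finite Hausdorff measure is rectifiable whenever that measure is absolutely continuous with respect to elliptic measure. The domain is arbitrary. The coefficients may be nonsymmetric and discontinuous, and their oscillation need only be square summable over scales at almost every point of the set. We also prove a quantitative form: for Dahlberg–Kenig–Pipher operators on corkscrew open sets with Ahlfors regular boundary, either the weak-$A_\infty$ property or Carleson measure estimates imply uniform rectifiability. No Harnack chain condition is assumed, and no singular integrals are used.

## 1. Introduction

Throughout, $d=n+1\ge3$, $\Omega\subset\mathbb R^d$ is open, and $L=-\operatorname{div}A\nabla$. The matrix $A$ is real, measurable and *elliptic*: $A\xi\cdot\xi\ge|\xi|^2/\Lambda$ and $|A\xi|\le\Lambda|\xi|$. It is extended by the identity outside $\Omega$. We write $B_R=B(0,R)$, $\delta_\Omega=\operatorname{dist}(\cdot,\partial\Omega)$ and $\sigma=\mathcal H^n|_{\partial\Omega}$. ADR means $n$-dimensional Ahlfors–David regular. Elliptic measure is denoted by $\omega_L$; for unbounded $\Omega$ it is the increasing limit, on $\partial\Omega$, of the elliptic measures of $\Omega\cap B_R$.

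### Known results

Akman, Badger, Hofmann and Martell [ABHM] proved that, in a uniform domain with ADR boundary, $\partial\Omega$ is rectifiable if and only if $\sigma\ll\omega_L$. Their $A$ is symmetric and locally Lipschitz, and $|\nabla A|$ satisfies a local $L^1$ Carleson condition. Later work went in three directions.

* **General domains.** For the Laplacian, absolute continuity implies rectifiability in every domain [AHM+]; see [AAM, ABoHM] for converses. Prat, Puliatti and Tolsa [PPT] extended this to Hölder coefficients. Merlo, Mourgoglou and Puliatti [MMP] reached coefficients whose modulus of mean oscillation $w$ satisfies $\int_0^1w(r)\log\frac1r\,\frac{dr}r<\infty$. These proofs use singular integrals.
* **Uniform domains.** Here much weaker conditions on $A$ suffice [AM, TZ]; see also [CMO]. Hofmann, Martell, Mayboroda, Toro and Zhao [HMMTZ] proved that, for an ADR boundary, $\omega_L\in A_\infty$ is equivalent to uniform rectifiability for Dahlberg–Kenig–Pipher (DKP) operators. These are the operators for which $|\nabla A|\delta_\Omega$ is bounded and $|\nabla A|^2\delta_\Omega\,dy$ is a Carleson measure.
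* **ADR boundaries without connectivity.** For the Laplacian, uniform rectifiability follows from weak-$A_\infty$ [HLMN, MT] or from Carleson measure estimates [GMT]. For variable coefficients this is known under an $L^1$ Carleson condition, and for Carleson perturbations of such operators [AGMT, CHM].

So, without connectivity, these results need summability of the first power of the oscillation of $A$, or of a reference matrix. We reach the second power, which is the classical threshold for absolute continuity in smooth domains [FJK].

### New results

For a ball $B$ put, as in [DLM],
$$\alpha(B)^2=\inf_{A_0\text{ constant}}\frac1{|B|}\int_{B\cap\Omega}|A-A_0|^2 .$$
Given $\kappa>0$, call a ball $B$ of radius $s$ *clear* if $\operatorname{cap}(2B\setminus\Omega)\le\kappa s^{n-1}$, where cap is Newtonian capacity. Let $\alpha_K(x,r)$ be the supremum of $\alpha(B)$ over the clear balls with $\overline B\subset B(x,r)$ and radius greater than $r/K$. It is $0$ if there are none. Our hypothesis at a point $x$ is:
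$$\text{for some }\kappa>0\text{ and all }K,\qquad\int_0^1\alpha_K(x,r)^2\,\frac{dr}r<\infty.\tag{SD}$$

**Theorem 1.** *Let $\Omega$ be any domain, and let $E\subset\partial\Omega$ be Borel with $\mathcal H^n(E)<\infty$. Suppose (SD) holds at $\mathcal H^n$-a.e. point of $E$. If $\mathcal H^n|_E\ll\omega_L$, then $E$ is $n$-rectifiable. If $\omega_L|_E\ll\mathcal H^n$, then $\omega_L|_E$ is an $n$-rectifiable measure.*

Condition (SD) follows from the simpler condition $\int_0^1\alpha(B(x,r))^2\,dr/r<\infty$. It therefore holds for all coefficients of Dini mean oscillation and for all square Dini moduli of continuity. For the modulus $(\log\frac1r)^{-s}$, [MMP] requires $s>2$, while Theorem 1 requires $s>1/2$. Also, $A$ need not have limits at the boundary. Theorem 1 does not contain the result of [AM], which assumes less about $A$ but requires a uniform domain.

The next theorem removes connectivity, corkscrews and symmetry from the equivalence in [ABHM], and replaces its $L^1$ condition by an $L^2$ one.

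**Theorem 2.** *Let $\Omega$ be a domain with ADR boundary, and let $A$ be locally Lipschitz in $\Omega$. Suppose that the measure*
$$d\mathfrak m'=\Big(\sup_{B(y,\delta_\Omega(y)/2)}|\nabla A|\Big)^2\delta_\Omega(y)\,dy$$
*is finite on bounded subsets of $\Omega$. For a Borel set $E\subset\partial\Omega$, we have $\sigma|_E\ll\omega_L$ if and only if $\sigma$-a.e. point of $E$ is the vertex of an open truncated cone contained in $\Omega$.*

In particular this property is the same for $L$ as for the Laplacian. For the quantitative theorem, define on $\Omega$ the measure
$$d\mathfrak m=\alpha\big(B(y,\delta_\Omega(y)/2)\big)^2\,\delta_\Omega(y)^{-1}\,dy .$$

**Theorem 3.** *Let $\Omega$ be an open set with ADR boundary and interior corkscrews. Suppose that $\mathfrak m(B(x,r))\le Cr^n$ for $x\in\partial\Omega$ and $r<\operatorname{diam}\partial\Omega$. Then $\partial\Omega$ is uniformly rectifiable if either*

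1. *$\omega_L$ is weak-$A_\infty$ with respect to $\sigma$, in the usual sense [CHM]; or*
2. *every bounded solution $h$ satisfies $\int_{B(x,r)\cap\Omega}|\nabla h|^2\delta_\Omega\le C\|h\|_\infty^2r^n$ for all $x\in\partial\Omega$ and $r>0$.*

All DKP operators satisfy the hypothesis, by Poincaré's inequality. For them uniform rectifiability implies (2) by [HMM], so the two properties are equivalent.

### Method

Among all half-space blow-ups of the Green function we select one of maximal flux. Maximality makes every blow-up a viscosity supersolution of a one-phase free boundary problem. After linearization, this shows that the flux near the extremal blow-up cannot exceed its maximum to first order. Flux is conserved, so it is nearly constant. A Rellich-type computation then shows that the normal direction is nearly constant too. We use the Green function as a coordinate, and in these coordinates $\nabla A$ enters the estimates only through its square.

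Extremal slopes are used for constant coefficients by Alt–Caffarelli [AC] and Lewis–Vogel [LV]. The viscosity linearization is modelled on De Silva [DS]. Identity (5.5) is an integration by parts familiar from Kenig–Pipher [KP].

## 2. The main proposition

Fix $\Lambda$, $M$, $\kappa$ and $\theta\in(0,1/4]$. A *configuration* in a ball $G$ consists of an open set $\Omega$, an elliptic matrix $A$, a closed set $F$, a 1-Lipschitz function $\rho\ge0$ on $\mathbb R^d$, and $u\in W^{1,2}(G)$, such that
$$0\le u\le M\rho,\qquad u=0\text{ quasi-everywhere on }G\setminus\Omega,\qquad\mu:=\operatorname{div}A\nabla u\ge0\ \text{ in }G .$$
To *rescale about* $(z,r)$ is to pass to $u(z+ry)/r$ and $\rho(z+ry)/r$, transforming $\Omega,A,F,G$ accordingly.

A point $y$ is *free* if $\rho(y)>0$ and $B(y,\rho(y)/100)$ is clear. For a unit vector $e$, a point $x$ is *$e$-flat at scale $r$* if for every $y\in B(x,r)$:

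* $y$ is free when $(y-x)\cdot e\ge\theta r$;
* $\operatorname{dist}(y,F)\le\theta r$ when $(y-x)\cdot e=0$.

Let $\mathcal N(x)\le\infty$ be the least number of intervals that cover $(\rho(x),1]$, where each interval either has the form $[r,2r]$, or consists of scales at which $x$ is $e$-flat for a single $e$.

**Proposition 4.** *There is $N=N(n,\Lambda,M,\kappa,\theta)$ with the following property. If a configuration in $B_N$ satisfies*
$$\mu(B_1)\ge\frac1M,\qquad\mu(B_N\setminus F)\le\frac1N,\qquad\sup_{x\in F\cap B_N}\int_{\rho(x)}^N\alpha_N(x,r)^2\frac{dr}r\le\frac1N,$$
*then $\mathcal N(x)\le N$ for some $x\in F\cap B_N$.*

Call a sequence of configurations *admissible* if their balls $G_k$ exhaust $\mathbb R^d$, the distances $\operatorname{dist}(0,F_k)$ are bounded, and for every $R$:

* **(A1)** $\mu_k(B_R\setminus F_k)\to0$;
* **(A2)** $\sup_{x\in F_k\cap B_R}\int_{\rho_k(x)}^R\alpha_R(x,r)^2\,dr/r\to0$;
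* **(A3)** $\inf_{x\in F_k\cap B_R}\mathcal N(x)\to\infty$.

By (A3), $\rho_k\to0$ uniformly on $F_k\cap B_R$. Admissibility is preserved by fixed rotations, translations and dilations.

In Sections 3–5 we assume that Proposition 4 fails, so that there is an admissible sequence with $\mu_k(B_1)\ge1/M$. Decreasing $\kappa$ only strengthens the proposition, so we take $\kappa$ small in terms of $n$. Constants may depend on $n,\Lambda,M,\kappa,\theta$ and on their subscripts.

## 3. Blow-ups

### Smoothing

Cover $G\cap\{\rho>0\}$ by balls $\frac12W_i$, where $W_i=B(y_i,r_i)$, $r_i=\rho(y_i)/100$, and the balls $\frac1{10}W_i$ are disjoint. The balls $16W_i$ have bounded overlap. Take a partition of unity $\psi_i\in C_c^\infty(W_i)$ with $|\nabla^l\psi_i|\le C_lr_i^{-l}$. These choices are rescaled along with the configuration. We work only at points $y$ with $B(y,\rho(y))\subset G$.

Let $A^i$ be the average of $A$ over $8W_i\cap\Omega$, or the identity if that set is empty. Put
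$$\varepsilon_i^2=\alpha(8W_i)^2+r_i^{-n}\mu(8W_i).$$

**Lemma 5.** *There is an $A^i$-harmonic function $u^i$ in $8W_i$ with $|\nabla^lu^i|\le C_lr_i^{-l}\sup_{16W_i}u$ on $7W_i$, and*
$$\int_{4W_i}|\nabla(u-u^i)|^2+r_i^{-2}|u-u^i|^2\le C\varepsilon_i^2r_i^{d}.$$

*Proof.* Let $r_i=1$ and $W=W_i$. Since $\nabla u=0$ a.e. off $\Omega$, we may set $A=A^i$ there. Caccioppoli's inequality gives $\mu(8W)+\|\nabla u\|_{L^2(8W)}\le C\sup_{16W}u\le C$. Using the fundamental solution, solve
$$\operatorname{div}A^i\nabla z=1_{8W}\,\mu+\operatorname{div}\big(1_{8W}(A^i-A)\nabla u\big).$$
Then
$$\|z\|_{L^1(8W)}\le C\mu(8W)+C\alpha(8W)\|\nabla u\|_{L^2(8W)}\le C\min\big(\varepsilon_i,\sup\nolimits_{16W}u\big).$$
So $u^i=u-z$ is $A^i$-harmonic and has the stated bounds. In particular $z$ is bounded and lies in $W^{1,2}(7W)$.

We also have $\operatorname{div}A\nabla z=\mu+\operatorname{div}((A^i-A)\nabla u^i)$. Test this with $\zeta^{2d}z$, where $\zeta\in C_c^\infty(7W)$ is a cutoff equal to $1$ on $4W$. With Hölder's inequality we get
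$$\|\nabla(\zeta^dz)\|_2\le C\varepsilon_i+C\|\zeta^{d-1}z\|_2\le C\varepsilon_i+C\|\zeta^dz\|_{2d/(d-2)}^{d/(d+2)}\|z\|_{L^1(8W)}^{2/(d+2)}.$$
The Sobolev and Young inequalities finish the proof. ∎

Put $v=\sum\psi_iu^i$ and $\bar A=\sum\psi_iA^i$, with $v=0$ where $\rho=0$. Then $v$ is Lipschitz, and
$$|\nabla^lv|\le C_l\rho^{1-l},\qquad|\nabla^l\bar A|\le C_l\rho^{-l}\qquad(l\ge0).\tag{3.1}$$

Suppose $y\in W_i\cap W_j$ and $8W_i$ is clear. Since $\kappa$ is small, $\Omega$ occupies at least half of $B(y,2r_i)\subset4W_i\cap4W_j$. Hence $|A^i-A^j|\le C(\varepsilon_i+\varepsilon_j)$. Interior estimates then give $|\nabla^l(u^i-u^j)(y)|\le Cr_i^{1-l}(\varepsilon_i+\varepsilon_j)$ for $l\le2$.

Now let $S\subset\{\rho>0\}$ be such that $8W_i$ is clear whenever $W_i$ meets $S$. Comparing $(\bar A,v)$ and $(A,u)$ with $(A^i,u^i)$ on each $W_i$, we obtain
$$\int_S\rho\big(|\nabla\bar A|^2+|\operatorname{div}\bar A\nabla v|^2\big)+\frac{|\bar A\nabla v-A\nabla u|^2}{\rho}+\frac{|v-u|^2}{\rho^3}\le C\sum_{W_i\cap S\ne\emptyset}\varepsilon_i^2r_i^n.\tag{3.2}$$

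### Limits

**Lemma 6.** *Every admissible sequence has a subsequence along which $\mu_k\rightharpoonup\mu_\infty$, $v_k\to V$ locally uniformly, and $u_k\to V$ in $L^2_{\rm loc}$. Moreover, for each component $D$ of $\{V>0\}$:*

1. *$\partial D\subset\operatorname{supp}\mu_\infty$, and each point of $\partial D$ is a limit of points of $F_k$.*
2. *If $S\subset D$ is compact and $k$ is large, then all points of $S$ are free. If $W_i$ meets $S$, then $8W_i$ is clear and misses $F_k$.*
3. *In $C^\infty_{\rm loc}(D)$, $v_k\to V$ and $\bar A_k\to A_D$, a constant matrix. The function $V$ is $A_D$-harmonic in $D$.*

*Proof.* The $\rho_k$ are locally bounded. By Caccioppoli's inequality and (3.1), we may assume that $\rho_k\to\rho_\infty$, $\mu_k\rightharpoonup\mu_\infty$, $v_k\to V$, and $u_k\to u_\infty$ in $L^2_{\rm loc}$. By (A1), each point of $\operatorname{supp}\mu_\infty$ is a limit of points of $F_k$. So $\rho_\infty=0$ on $\operatorname{supp}\mu_\infty$.

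Let $\overline B$ be a ball missing $\operatorname{supp}\mu_\infty$, and let $\tilde u_k\ge u_k$ be the $A_k$-harmonic replacement of $u_k$ in $B$. Then
$$\|\nabla(\tilde u_k-u_k)\|_{L^2(B)}^2\le\Lambda\,\mu_k(B)\sup\nolimits_Bu_k\to0 .$$
By the De Giorgi–Nash–Moser estimates, $\tilde u_k\to u_\infty$ locally uniformly in $B$, and either $u_\infty\equiv0$ or $u_\infty>0$ in $B$. In the first case $u_k\to0$ locally uniformly. In the second case, a fixed multiple of $\tilde u_k-u_k$ is a test function showing that $\operatorname{cap}(S\setminus\Omega_k)\to0$ for compact $S\subset B$.

The same alternative therefore holds on each component $D'$ of $\mathbb R^d\setminus\operatorname{supp}\mu_\infty$. Let $S\subset D'\cap\{\rho_\infty>0\}$ be compact. The balls $W_i$ meeting $S$ have radii bounded below, and the corresponding balls $16W_i$ stay in a compact subset of $D'$.

If $u_\infty\equiv0$ on $D'$, then $V=0$ on $S$ by Lemma 5. If $u_\infty>0$ on $D'$, then $\rho_\infty>0$ on $D'$ and statement (2) holds there. For these balls $\varepsilon_i\to0$, by (A1) and (A2). Now (3.1) and (3.2) give $V=u_\infty$ on $D'$, and they give (3) along a further subsequence.

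Finally, $V=u_\infty=0$ a.e. on $\{\rho_\infty=0\}$. So $V=u_\infty$, and the components of $\{V>0\}$ are among the sets $D'$. ∎

### The largest flux

Call $(A_0,p)$, with $p\ne0$, a *flat pair* if some admissible sequence has $v_k\to p\cdot y$ and $\bar A_k\to A_0$ locally uniformly in $\{p\cdot y>0\}$. Its *flux* is
$$\Theta(A_0,p)=\frac{A_0p\cdot p}{|p|}.$$

**Lemma 7.** *In Lemma 6, let a ball contained in $D$ touch $\partial D$ at $z$, with inner normal $e$. Then for some $\lambda>0$, $V(z+sy)/s\to\lambda\,e\cdot y$ as $s\to0$, locally uniformly in $\{e\cdot y>0\}$. The pair $(A_D,\lambda e)$ is flat.*

*Proof.* The expansion is standard (compare [CS]). After a linear change of variables, $V$ is harmonic in a ball $B$ touching $\partial D$ at $z$, so it is the Poisson integral of its boundary values. Since $V(y)\le C|y-z|$, Fatou's lemma gives $\int_{\partial B}V(\xi)|\xi-z|^{-d}\,d\xi<\infty$. Dominated convergence gives the expansion, with $\lambda$ a positive multiple of this integral.

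Choose $z_k\in F_k$ tending to $z$. Rescale the $k_j$-th configuration about $(z_{k_j},1/j)$. If $k_j\to\infty$ fast enough, the new sequence is admissible and exhibits the flat pair. ∎

For the sequence with $\mu_k(B_1)\ge1/M$, Caccioppoli's inequality shows that $V\not\equiv0$. Also $V$ vanishes at any limit of points of $F_k$. So flat pairs exist, by Lemma 7.

By (3.1) the flat pairs form a bounded set. For the sequence exhibiting a flat pair we may assume $\operatorname{dist}(0,F_k)\to0$, by Lemma 6. A diagonal argument then shows that a limit of flat pairs with $p\ne0$ is flat. Hence the flux attains a positive maximum. Multiplying every $u$, and $M$, by one constant, **we assume that this maximum is $1$.**

Call $(A_0,U)$ a *supersolution* if $A_0$ is a constant elliptic matrix, $U\ge0$ is Lipschitz on $\mathbb R^d$ with the constant from (3.1), $U$ is $A_0$-harmonic in $\{U>0\}$, and
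$$\Theta(A_0,\nabla\psi(z))\le1\tag{3.3}$$
whenever $\psi$ is smooth, $\psi\le U$ near $z$, $\psi(z)=U(z)=0$ and $\nabla\psi(z)\ne0$.

Every pair $(A_D,V1_D)$ from Lemma 6 is a supersolution. Indeed, $\{\psi>0\}$ contains a ball touching $\partial D$ at $z$, and then $\lambda\ge|\nabla\psi(z)|$ in Lemma 7.

## 4. Linearization

Write $y=(y',y_d)$, $H=\{y_d>0\}$ and $\mathcal C=\{y_d>4\Lambda(1+|y'|)\}$. For an elliptic matrix $A$, let $A'$ be its upper left $n\times n$ block, and put
$$a=A_{dd},\qquad b_j=A_{jd},\qquad\beta_j=A_{jd}+A_{dj}\quad(j\le n),\qquad\ell=(\beta,a).$$
Then
$$\Theta(A,e_d/a+\xi)=1+\ell\cdot\xi+O(|\xi|^2).\tag{4.1}$$

**Lemma 8.** *Let $w:\overline H\to(-\infty,\infty]$ be lower semicontinuous, and $A_0$-harmonic in $H$. Suppose*
$$w\ge-C(1+|y|)\ \text{ on }\overline H,\qquad w\le C(1+|y|)\ \text{ on }\mathcal C.\tag{4.2}$$
*Suppose that $\partial_\ell\psi(z)\le0$ whenever $\psi$ is smooth and $w-\psi$ has a finite local minimum at $z\in\partial H$. Then $\partial_\ell w\le0$ in $H$. If $w=0$ in $H$, then $w\ge0$ on $\partial H$.*

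*Proof.* After a linear map preserving $H$, we may assume that $w$ is harmonic and that $\ell=(\ell',1)$. The polynomial
$$Q=|y'-y_d\ell'|^2-(n+|\ell'|^2)y_d^2$$
is harmonic, and $\partial_\ell Q=0$ on $\partial H$. For a suitable constant $C$, the function $\tilde w=w+Q+C$ is nonnegative on $\{0\le y_d\le1\}$ and tends to infinity there as $|y'|\to\infty$. Put
$$\Xi(\xi,s)=\cosh(s|\xi|)-i\,\ell'\cdot\xi\,\frac{\sinh(s|\xi|)}{|\xi|}.$$
For $0\le s<T\le1$, let $K_{s,T}$ be the Schwartz function on $\mathbb R^n$ with Fourier transform $\Xi(\cdot,s)/\Xi(\cdot,T)$.

Let $\varphi\in C_c^\infty(\mathbb R^n)$ satisfy $\varphi\le\tilde w(\cdot,T)$. The function $\Psi(\cdot,s)=K_{s,T}*\varphi$ is harmonic, smooth and bounded on the closed slab $\{0\le y_d\le T\}$. It equals $\varphi$ at the top, and $\partial_\ell\Psi=0$ at the bottom. For $\epsilon>0$, the function $\tilde w-\Psi+\epsilon(T-y_d)$ attains its minimum on the slab. By the hypothesis and the strong maximum principle, it does so at the top. So $\tilde w\ge\Psi$.

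Harnack chains and (4.2) give an exponent $l$ such that $|\nabla w|\le C((1+|y|)/y_d)^l$ in $H$. We may therefore let $\varphi$ increase to $\tilde w(\cdot,T)$, and get
$$\tilde w(\cdot,s)\ge K_{s,T}*\tilde w(\cdot,T),\qquad0\le s<T\le1.\tag{4.3}$$
Here $K_{0,T}=T^{-n}K(\cdot/T)$, with $\int K=1$ and $\int\xi K(\xi)\,d\xi=-\ell'$. If $w=0$ in $H$, take $s=0$ and let $T\to0$ to obtain the last assertion.

Now convolve $\tilde w|_H$ in $y'$ with a nonnegative mollifier $\phi$, and call the result $\hat w$. Tangential derivatives can be put on $\phi$, and $\partial_d^2=-\Delta_{y'}$. So for $y_d\le1$ all derivatives of $\hat w$ are $O((1+|y|)^{l+2}y_d^{-l})$, with the same $l$. Integrating repeatedly in $y_d$, we see that $\hat w$ is smooth up to $\partial H$, with derivatives of polynomial growth. Convolve (4.3) with $\phi$ and let $s\to0$:
$$\hat w(y',0)\ge\int K(\xi)\,\hat w(y'-T\xi,T)\,d\xi .$$
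Differentiating at $T=0$ gives $\partial_\ell\hat w\le0$ on $\partial H$.

Hence $Y=(\partial_\ell w*\phi)^+$, extended by zero, is subharmonic in $\mathbb R^d$. It satisfies $Y\le C((1+|y|)/|y_d|)^l$. The sub-mean value inequality for $Y^p$ holds, with a constant, for every $p>0$. Applying it on large balls with $p=1/(2l)$ shows that $Y$ is bounded. Since $Y$ vanishes on a half-space, averaging over large balls gives $\sup Y\le\frac12\sup Y$. So $Y=0$. Now let $\phi$ tend to a Dirac mass. ∎

A *model* is a pair $(A_0,w)$ such that $w$ is $A_0$-harmonic in $H$, $\partial_\ell w\le0$, and the bounds (4.2) hold in $H$ with a fixed constant.

**Lemma 9.** *Fix $C_1$. There is a choice of the constant in the definition of a model for which the following holds. Let $S\subset H$ be compact, let $\gamma>0$, and let $\delta$ be small in terms of $S$ and $\gamma$. If $(A_1,U)$ is a supersolution, $a_1=(A_1)_{dd}$, and*
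$$|U-y_d/a_1|\le C_1\delta(1+|y|)\quad\text{on }\mathcal C,\tag{4.4}$$
*then $U>0$ on $S$, and some model $(A_0,w)$ satisfies*
$$|A_1-A_0|+\|\delta^{-1}(U-y_d/a_1)-w\|_{C^2(S)}\le\gamma .$$

*Proof. Step 1.* Consider supersolutions $(A_j,U_j)$ with $A_j\to A_0$, and numbers $\lambda_j\to0$. Assume that $w_j=(U_j-y_d/a_j)/\lambda_j$ is at least $-C(1+|y|)$ on $\mathbb R^d$ and at most $C(1+|y|)$ on $\mathcal C$.

Then $U_j>0$ on any compact subset of $H$ for large $j$. By Harnack's inequality, a subsequence of $w_j$ converges in $C^\infty_{\rm loc}(H)$. Put $w(z)=\liminf_{j\to\infty,\,y\to z}w_j(y)$. Since $U_j\ge0$, we have $w=+\infty$ off $\overline H$. We claim that $w$ satisfies the hypotheses of Lemma 8.

Suppose $w-\psi$ has a finite local minimum at $z\in\partial H$, with $\partial_\ell\psi(z)>0$. Replace $\psi$ by $\psi-|y-z|^2-\epsilon y_d+Ky_d^2$, with $\epsilon$ small and $K$ large. The minimum becomes strict, $\partial_\ell\psi(z)$ stays positive, and $\operatorname{div}A_j\nabla\psi>0$ near $z$.

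Along a subsequence, $w_j-\psi$ has local minima $z_j\to z$. Thus $y_d/a_j+\lambda_j\psi$, plus a constant, touches $U_j$ from below at $z_j$. This is impossible where $U_j$ is $A_j$-harmonic, so $U_j(z_j)=0$. Then (3.3) and (4.1) give $\partial_\ell\psi(z)\le0$. This contradiction proves the claim.

*Step 2.* We show that, for small $\delta$, (4.4) implies $U\ge y_d/a_1-C\delta(1+|y|)$ on all of $\mathbb R^d$. Otherwise there are supersolutions $(A_j,U_j)$ satisfying (4.4) with $\delta_j\to0$, for which
$$\lambda_j:=\sup_y\frac{y_d/a_j-U_j(y)}{1+|y|}\qquad\text{satisfies}\qquad\lambda_j/\delta_j\to\infty .$$
Choose $y_j$ where the quotient exceeds $\lambda_j/2$, and rescale about $(0,1+|y_j|)$. This preserves (4.4) and the bound $U_j\ge y_d/a_j-\lambda_j(1+|y|)$. Now $U_j\le y_d/a_j-\lambda_j/2$ at some point of $\overline{B_1}$.

A subsequential limit of $U_j$ is nonnegative, $A_0$-harmonic where positive, and equal to $y_d/a$ on $\mathcal C$. By analyticity it equals $y_d/a$ on $H$. Hence $\lambda_j\to0$, and Step 1 applies. Its limit $w$ vanishes on $\mathcal C$, hence on $H$, but is at most $-1/2$ at some point of $\overline H$. This contradicts Lemma 8.

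The lemma now follows by contradiction from Step 1 with $\lambda_j=\delta_j$. ∎

For a model, put
$$Z_w(\xi,s)=(g_w,m_w)(\xi,s)=(-a\nabla_{y'}w,\ \partial_\ell w)(\xi,as),$$
so that $m_w\le0$. By Harnack's inequality, $Z_w$ and $\nabla Z_w$ are bounded on each compact subset of $H$, uniformly over all models.

**Lemma 10.** *Every model satisfies*
$$\int_{|\xi|\le1}|Z_w(\xi,s)|\,d\xi\le C\log(1/s),\qquad0<s\le1/2.\tag{4.5}$$
*If $\eta$ and $\gamma$ are small and $\eta\le s\le2\eta$, then at the point $(0,s)$,*
$$m_w^2+s|Z_w||\nabla Z_w|\le C\eta+C_\eta\int_{|\xi|<1/2}\ \inf_{\gamma\le s'\le6\gamma}|m_w(\xi,s')|\,d\xi.\tag{4.6}$$

*Proof.* The nonnegative solution $\phi=-\partial_\ell w$ has a Herglotz representation
$$\phi(y)=c_0y_d+\int P(y'-\xi,y_d)\,d\nu(\xi),\qquad c_0+\int(1+|\xi|)^{-d}\,d\nu\le C .$$
Here $P(y)\approx y_d|y|^{-d}$ and $|\nabla^lP(y)|\le C_l|y|^{1-d-l}$. Hence $\int_{|y'|\le R}|\nabla\phi(y',s)|\,dy'\le C_R/s$ for $s\le R$. Integrating $\partial_\ell\nabla w=-\nabla\phi$ along segments in the direction $\ell$ gives (4.5).

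Let $\nu_0=\nu(\{|\xi|\le1/4\})\le C$. For $|y|\le1/8$,
$$\phi\le Cy_d+C\nu_0y_d^{-n},\qquad|\nabla\phi|+|\nabla^2\phi|\le C+C\nu_0y_d^{-n-2}.$$
Integrating along a short segment of fixed length gives $|\nabla w|+|\nabla^2w|\le C+C_\eta\nu_0$ at $(0,as)$. So the left side of (4.6) is at most $C\eta+C_\eta\nu_0$. By the lower bound for $P$, the integral in (4.6) is at least $c\nu_0$. ∎

## 5. Proof of Proposition 4

Take an admissible sequence exhibiting a flat pair of flux $1$, and pass to the subsequence in Lemma 6. After a rotation, $v_k\to y_d/a_\infty$ and $\bar A_k\to A_\infty$ in $C^\infty_{\rm loc}(H)$, where $a_\infty=(A_\infty)_{dd}$.

We choose small parameters $\eta$, then $\gamma$, then $\delta$, and finally let $k\to\infty$. The symbol $o(1)$ refers to this last limit. We mostly omit the index $k$.

### Coordinates

For $x\in\mathbb R^n$ with $|x|<10$, let $h(x,2)$ be the solution of $v(x,h)=2$ near $2a_\infty$. Continue it by the equation $\partial_th=1/\partial_dv(x,h)$, as long as $0<t<3$ and $(x,h)$ stays in the open set where $v$ is smooth and $\partial_dv>0$. This defines a smooth function $h$ on an open set $O$. The map $\Phi(x,t)=(x,h(x,t))$ is a diffeomorphism onto its image, and $v\circ\Phi=t$.

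Let $\mathbf A=\bar A\circ\Phi$, with entries $A',a,b,\beta$ as in Section 4. Put
$$g=\nabla_xh,\qquad q=a-\beta\cdot g+A'g\cdot g,\qquad m=\frac q{\partial_th}-1,\qquad J=b-A'g,\qquad Z=(g,m).$$
Thus $1+m$ is the flux of $\bar A\nabla v$ through a level set, per unit of projected area. Since $\nabla v\circ\Phi=(-g,1)/\partial_th$, a change of variables gives
$$\partial_tg=\nabla_x\frac q{1+m},\qquad\partial_tm+\operatorname{div}_xJ=f:=\partial_th\cdot(\operatorname{div}\bar A\nabla v)\circ\Phi.\tag{5.1}$$
Also $Z\to0$ locally uniformly in $\{t>0\}$. Wherever $|Z|\le1/2$, we have $c\le\partial_th\le3\Lambda$. There we also have $t|\nabla Z|\le C$, by (3.1) and the bound $t\le C\rho\circ\Phi$.

### The stopping time

Let $C_2\ge1$ be such that $\operatorname{dist}(y,\partial D)|\nabla U(y)|\le C_2U(y)$ for all positive solutions, in any domain $D$, of constant coefficient elliptic equations. Put $K_0=5\Lambda C_2$ and $K_1=2(K_0+4\Lambda)/\theta$.

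Choose $R_k\to\infty$ so slowly that $B_{R_k}\subset G_k$ and $R_k^{n+1}\mu(B_{R_k}\setminus F)\to0$. Let $\bar\mu$ be the projection to $\mathbb R^n$ of $\mu|_{B_{R_k}\setminus F}$.

A point of $\{|x|\le9\}\times(0,1]$ is *good* if it has a neighbourhood in $O$ on which the following hold.

* **(G1)** $|Z|<\delta$.
* **(G2)** $\bar\mu(\overline B(x,R_kt))<t^n/R_k$.
* **(G3)** With $Y=\Phi(x,t)$, every $y\in B(Y,K_1t)$ with $y_d\ge Y_d$ is free, and satisfies $\operatorname{dist}(y,F)\le K_0t$ if $y_d=Y_d$.

The other points are *bad*. Conditions (G1) and (G2) are open. Define
$$\tau(x)=\sup\big(\{0\}\cup\{t'-|x-x'|:(x',t')\text{ is bad}\}\big).$$
This function is 1-Lipschitz, and points with $t>\tau(x)$ are good. By Lemma 6, $\sup\tau\to0$.

If $(x,t)$ is good and $|z-\Phi(x,t)|\le4\Lambda t$, then $z$ is $e_d$-flat at scale $K_1t/2$. This follows directly from (G3) and the choice of $K_1$. It has two consequences.

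**(i)** *For large $k$, $\tau>0$ on $\{|x|\le9\}$.* If $\tau(x)=0$, then $z=\lim_{t\to0}\Phi(x,t)$ lies in the closed set $F$ and is $e_d$-flat at all scales in $(0,1]$. So $\mathcal N(z)\le1$, contrary to (A3).

**(ii)** *If $|x_k|\le9$ and $\tau(x_k)<t_k\le1$, then rescaling about $(\Phi(x_k,t_k),t_k)$ gives an admissible sequence.* The distance to $F$ is bounded by (G3). Condition (A1) follows from (G2), and (A2) is inherited. For $R\ge1$, each point of $B(\Phi(x_k,t_k),Rt_k)$ is $e_d$-flat at all scales in $[K_1Rt_k/2,1]$. So rescaling lowers its value of $\mathcal N$ by at most $C_R$, and (A3) holds.

**Lemma 11.** *Let $\delta$ be small in terms of $\gamma$, and let $k$ be large. Let $|x_0|\le7$ and $\tau_0=\tau(x_0)$. Then the points*
$$(x_0+\tau_0\xi,\ \tau_0s),\qquad|\xi|\le1,\quad\gamma\le s\le2,$$
*lie in $O$ and satisfy (G3). On this set, as a function of $(\xi,s)$, $Z/\delta$ is within $\gamma$ of $Z_w$ in $C^1$ for some model $w$.*

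*Proof.* Fix a small $\delta$ and any sequence of points $x_0=x_k$. It suffices to prove the conclusion along a subsequence.

Let $a_1$ be a subsequential limit of $a(x_k,2\tau(x_k))$. Dilate by $1/\tau(x_k)$, and translate so that $\Phi(x_k,2\tau(x_k))$ goes to $(0,2a_1)$. By (ii), Lemma 6 applies. Let $D$ be the component containing $(0,2a_1)$, where $V=2$, and let $U=V1_D$.

On the cone $\{s>1+|\xi|\}$ the rescaled functions $h$ are uniformly Lipschitz, by (G1). A subsequence converges to a function $h_\infty$ with $V(\xi,h_\infty(\xi,s))=s$. By connectedness these points lie in $D$. Passing to the limit in (G1) gives $\nabla h_\infty=(0,a_1)+O(\delta)$. So $(A_D,U)$ is a supersolution satisfying (4.4), with $C_1$ depending only on $n$ and $\Lambda$.

Apply Lemma 9, with a large compact set $S$ and a precision much smaller than $\gamma$. On $S$ we have $\partial_dU\ge1/(2\Lambda)$, and $v_k\to U$ and $\bar A_k\to A_D$ smoothly. So the equation defining $h$ can be continued past $s=\gamma$.

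Now $Z$ is the value at $(\bar A,\nabla v)\circ\Phi$ of the map
$$(A,p)\mapsto\big(-p'/p_d,\ Ap\cdot p/p_d-1\big).$$
This map vanishes at $p=e_d/a$, where its differential in $p$ is $\xi\mapsto(-a\xi',\ell\cdot\xi)$. The $C^1$ approximation follows.

The points $y$ in (G3) lie in $S$, so they are free. If $y_d=Y_d$, then $U(y)\le2s$, so $\operatorname{dist}(y,\partial D)\le4\Lambda C_2s<K_0s$. Lemma 6(1) now gives the rest of (G3). ∎

Consequently $\mathcal R=\{|x|\le6,\ \gamma\tau(x)\le t\le1\}$ lies in $O$, and $|Z|\le C_\gamma\delta\le1/2$ on $\mathcal R$.

**Lemma 12.** *We have*
$$\int_{\mathcal R}t\,(|\nabla\mathbf A|^2+f^2)=o(1).\tag{5.2}$$
*Uniformly over Lipschitz functions $\varphi$ supported in $\mathcal R$,*
$$\Big|\int f\varphi\Big|\le o(1)\Big(\|\varphi\|_\infty+\Big(\int t|\nabla\varphi|^2\Big)^{1/2}\Big).\tag{5.3}$$

*Proof.* In this proof constants may depend on anything except $k$. Take any sequence $(x_k,t_k)\in\mathcal R$, put $t_k'=\max(t_k,2\tau(x_k))$, and rescale about $(\Phi(x_k,t_k'),t_k')$. By (ii), Lemma 6 applies.

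Along a subsequence, $\Phi(x_k,t_k)$ tends to a point $y\in\overline{B_{3\Lambda}}$ with $V(y)\ge\gamma/2$. By (G3), $\rho_\infty$ and $V$ vanish somewhere in $\overline{B_{K_0}}$. So the boundary of the component containing $y$ meets $\overline{B_{K_0}}$, and $\mu_\infty(B_{2K_0})>0$.

Since the sequence was arbitrary, the following statements hold uniformly for large $k$. First, $\rho\circ\Phi\approx t$ on $\mathcal R$. Second, there are $K$ and $c>0$ such that, for each $W_i$ meeting $\Phi(\mathcal R)$, the ball $8W_i$ is clear and misses $F$, and $\mu(F\cap KW_i)\ge cr_i^n$.

Sum over these $i$, and let $R$ be large. By (A1), $\sum\mu(8W_i)\le C\mu(B_R\setminus F)\to0$. A point $z$ lies in boundedly many balls $KW_i$ of each dyadic size, and for these $\rho(z)\le(K+100)r_i$. So by (A2),
$$\sum\alpha(8W_i)^2r_i^n\le C\int_F\sum_{i:\,z\in KW_i}\alpha(8W_i)^2\,d\mu(z)\le C\int_{F\cap B_R}\int_{\rho(z)}^R\alpha_R(z,r)^2\frac{dr}r\,d\mu(z)\to0 .$$
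Thus the right side of (3.2) tends to zero for $S=\Phi(\mathcal R)$, which gives (5.2). With $\tilde\varphi=\varphi\circ\Phi^{-1}$,
$$\int f\varphi=\int\tilde\varphi\,d\mu-\int(\bar A\nabla v-A\nabla u)\cdot\nabla\tilde\varphi .$$
The Cauchy–Schwarz inequality gives (5.3). ∎

### Cutoffs

Let $\vartheta_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\epsilon\in\{2\gamma,\eta\}$ put $\vartheta^\epsilon(x,t)=\vartheta_0(t/(\epsilon\tau(x)))$. Then
$$\int\partial_t\vartheta^\epsilon\,dt=1,\qquad0\le t\,\partial_t\vartheta^\epsilon\le C,\qquad|\nabla_x\vartheta^\epsilon|\le2\epsilon\,\partial_t\vartheta^\epsilon .$$
For $j\in\{2,4\}$, let $\zeta_j$ be a fixed smooth cutoff, equal to $1$ on $\{|x|\le j\}\times[0,\frac12]$ and supported in $\{|x|<j+1\}\times(-1,1)$. For $\chi=\zeta_j\vartheta^\epsilon$ we have
$$\int|\nabla\chi|+t|\nabla\chi|^2\le C,\qquad\int|Z|\,|\nabla\zeta_j|\,\vartheta^\epsilon=o(1).\tag{5.4}$$

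If $\varphi$ is Lipschitz and supported in $\mathcal R$, $X$ is smooth and $i\le n$, integration by parts gives
$$\int\varphi\,\partial_iX=\int t\,(\partial_i\varphi\,\partial_tX-\partial_t\varphi\,\partial_iX).\tag{5.5}$$

For $P\ge0$ on $\mathbb R^n$, let $\langle P\rangle(x)$ be its average over $B(x,\tau(x)/2)$. Since $\tau$ is 1-Lipschitz, Fubini's theorem gives, for $j\le6$,
$$\int_{|x|\le j}P\le C\int_{|x|\le j+1}\langle P\rangle,\qquad\int_{|x|\le j}\langle P\rangle\le C\int_{|x|\le j+1}P.\tag{5.6}$$

### The flux is nearly constant

Take $\chi=\zeta_4\vartheta^{2\gamma}$. By (5.1) and (5.3),
$$\int m\,\partial_t\chi+(b-A'g)\cdot\nabla_x\chi=o(1).$$
By (5.5), (5.2) and (5.4), $\int b\cdot\nabla_x\chi=-\int\chi\operatorname{div}_xb=o(1)$. Therefore
$$\Big|\int\zeta_4\,m\,\partial_t\vartheta^{2\gamma}\Big|\le C\gamma\int\zeta_4\,|g|\,\partial_t\vartheta^{2\gamma}+o(1).$$

In the coordinates of Lemma 11, over $|\xi|\le1/2$, the function $\partial_t\vartheta^{2\gamma}$ is supported in $\gamma\le s\le6\gamma$. So (4.5) and (5.6) bound the last integral by $C\delta\log(1/\gamma)$. Since $m_w\le0$, we also have $m\le\gamma\delta$ on this support. Hence $P(x)=\int|m|\,\partial_t\vartheta^{2\gamma}\,dt$ satisfies
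$$\int_{|x|\le4}P\le C\delta\gamma\log(1/\gamma)+o(1).$$

From now on $\chi=\zeta_2\vartheta^\eta$. Put
$$\mathcal B=\int\big(m^2+t|Z||\nabla Z|\big)|\nabla\chi|,\qquad\mathcal E=\int t\chi|\nabla Z|^2<\infty .$$
By Lemma 11 and (4.6), for $\eta\tau(x)\le t\le2\eta\tau(x)$,
$$m^2+t|Z||\nabla Z|\le C\eta\delta^2+C_\eta\big(\delta\langle P\rangle(x)+\gamma\delta^2\big).$$
Use (5.4) and (5.6), and choose $\gamma$ so small that $C_\eta\gamma\log(1/\gamma)\le\eta$. We obtain
$$\mathcal B\le C\eta\delta^2+o(1).\tag{5.7}$$

### The normal is nearly constant

Write $X\simeq Y$ if $|X-Y|\le C\mathcal B+(C_\gamma\delta+o(1))\mathcal E+o(1)$. Repeated indices run from $1$ to $n$. By (5.1) and the symmetry of $\nabla_xg$, up to errors $O(C_\gamma\delta|\nabla Z|+|\nabla\mathbf A|+|f|)$ we have
$$\partial_tJ=-A'\partial_tg,\qquad\partial_tm=-\operatorname{div}_xJ=A'_{jl}\partial_jg_l,\qquad\partial_tg_l=-a\,\partial_lm-\beta_i\partial_ig_l.\tag{5.8}$$
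By (5.2), these errors contribute $\simeq0$ to any quadratic expression in $\nabla Z$ integrated against $t\chi$.

If $z_1,z_2$ are components of $Z$ and $p$ is a polynomial in the entries of $\mathbf A$, integration by parts in $x$ gives
$$\int t\chi\,p\,\partial_iz_1\,\partial_jz_2\simeq\int t\chi\,p\,\partial_jz_1\,\partial_iz_2.\tag{5.9}$$

Multiply the second equation in (5.1) by $\chi m$ and integrate. We have $\int f\chi m\simeq0$ by (5.3), and $\int\chi m\,\partial_tm=-\frac12\int m^2\partial_t\chi\simeq0$. Using (5.5), (5.8) and (5.9) in turn,
$$\begin{aligned}0\simeq\int\chi m\operatorname{div}_xJ&\simeq\int t\chi\,(\nabla_xm\cdot\partial_tJ-\partial_tm\operatorname{div}_xJ)\\
&\simeq\int t\chi\,\big(aA'\nabla_xm\cdot\nabla_xm+A'_{jl}\beta_i\,\partial_jm\,\partial_ig_l+(\partial_tm)^2\big)\\
&\simeq\int t\chi\,\big(aA'\nabla_xm\cdot\nabla_xm+(\beta\cdot\nabla_xm)\,\partial_tm+(\partial_tm)^2\big).\end{aligned}$$
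The last bracket equals $a\,\mathbf A\xi\cdot\xi$ with $\xi=(\nabla_xm,\partial_tm/a)$. By ellipticity, $\int t\chi|\nabla m|^2\simeq0$.

Let $S$ be the symmetric part of $A'$. By (5.8) and (5.9),
$$0\simeq\int t\chi(\partial_tm)^2\simeq\int t\chi\,S_{ij}S_{lr}\,\partial_ig_j\,\partial_lg_r\simeq\int t\chi\operatorname{tr}\big((S\nabla_xg)^2\big)\ge c\int t\chi|\nabla_xg|^2 .$$
The last relation in (5.8) controls $\partial_tg$. Thus $\mathcal E\simeq0$. For small $\delta$ and large $k$, this gives $\mathcal E\le C\mathcal B+o(1)$.

Finally, (5.1) and (5.5) give
$$\frac12\int|g|^2\partial_t\chi=-\int\chi\,g_j\,\partial_j\frac q{1+m}\le C\mathcal E+C\mathcal B+o(1).$$
Combining these estimates with (5.4) and (5.7),
$$\mathcal E+\int\zeta_2|Z|^2\partial_t\vartheta^\eta\le C\eta\delta^2+o(1).\tag{5.10}$$

### The contradiction

Let $Z^*(x)=\sup\{|Z(x,t)|:\tau(x)/2\le t\le2\tau(x)\}$. For such $t$ we have $Z(x,t)=\int_0^t\partial_s(\vartheta^\eta Z)\,ds$. So the Cauchy–Schwarz inequality and (5.10) give
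$$\int_{|x|\le2}(Z^*)^2\le C\delta^2\eta\log(1/\eta)+o(1).\tag{5.11}$$

Let $|x|\le1$. By (i), the supremum defining $\tau(x)$ is attained at a bad point $(x',t')$. Then $|x-x'|<t'=\tau(x')$. By Lemma 11, (G3) holds near $(x',t')$. So (G1) or (G2) fails at $(x',t')$.

Thus the unit ball of $\mathbb R^n$ is covered by balls $B(x',t')$ of two kinds. We estimate each union by the Vitali covering lemma.

* The balls for which (G2) fails cover a set of measure at most $CR_k^{n+1}\bar\mu(\mathbb R^n)=o(1)$.
* If (G1) fails, the $C^1$ bound in Lemma 11 at $s=1$ gives $Z^*\ge\delta/2$ on $B(x',ct')$, with $c$ independent of $\eta,\gamma,\delta$. By (5.11), these balls cover a set of measure at most $C\eta\log(1/\eta)+o(1)$.

For small $\eta$ and large $k$, this is impossible. Proposition 4 is proved. ∎

## 6. Proofs of the theorems

Proposition 4 will be applied to $A^T$, which has the same numbers $\alpha$ as $A$.

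First suppose that $\partial\Omega$ is ADR, and consider radii at most a fixed multiple of $\operatorname{diam}\partial\Omega$. A surface ball of radius $s$ has capacity at least $cs^{n-1}$. So for small $\kappa$, every clear ball $B$ satisfies $\frac32B\subset\Omega$. Comparing averages of $A$ along chains of balls $B(y,\delta_\Omega(y)/2)$ with $y\in B$, we get, for $x\in\partial\Omega$,
$$\alpha_K(x,r)^2\le C_Kr^{-n}\,\mathfrak m\big(\{y\in B(x,r):\delta_\Omega(y)\ge r/(2K)\}\big).\tag{6.1}$$

**Lemma 13.** *In Theorem 1, suppose that $\mathcal H^n|_E\ll\omega_L$ and $\mathcal H^n(E)>0$. Then there is a compact set $F_0\subset E$ of positive measure, almost every point of which is the vertex of an open truncated cone missing $F_0$. If $\partial\Omega$ is ADR, the cone can be taken inside $\Omega$.*

*Proof.* For large $R$, the elliptic measure of the component $\Omega'$ of $\Omega\cap B_R$ containing the pole is not singular with respect to $\mathcal H^n|_E$. Fix a ball $B^0\Subset\Omega'$. Let $u\in W_0^{1,2}(\Omega')$ solve $-\operatorname{div}A^T\nabla u=1_{B^0}$, and extend it by zero. Away from $B^0$,
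$$\operatorname{div}A^T\nabla u=\mu:=\int_{B^0}\omega^p_{L,\Omega'}\,dp .$$
By Harnack's inequality, $\mu$ is comparable to the elliptic measure of $\Omega'$.

The averages of $u$ over small balls tend to zero at quasi-every point outside $\Omega'$, hence at $\mathcal H^n$-a.e. such point. Use this, the density theorems [Ma, Chapter 6] and Egorov's theorem to choose a compact $F_0\subset E\cap\partial\Omega'$ of positive measure such that:

* $\mu\ge c\,\mathcal H^n|_{F_0}$, and $\mu(B(x,r))\le Cr^n$ for $x\in F_0$ and $r>0$;
* the averages of $u$ tend to zero at each point of $F_0$;
* (SD) holds on $F_0$ with a single small $\kappa$, and for each $K$ its integral converges uniformly on $F_0$.

For $x\in F_0$ and small $r$, let $\tilde u\ge u$ be the $A^T$-harmonic replacement of $u$ in $B(x,2r)$. Then $\tilde u-u$ is the Green potential of $\mu$. The standard bound for the Green function gives
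$$\tilde u(x)\le C\int_{B(x,2r)}|x-y|^{1-n}\,d\mu(y)\le Cr .$$
By Harnack's inequality, $u\le Cr$ on $B(x,r)$. So $u\le M\rho$ near $F_0$, where $\rho=\operatorname{dist}(\cdot,F_0)$.

If the lemma fails, there is a compact $F\subset F_0$ of positive measure containing no vertex of the required kind. By the density theorems, there are $x_0\in F$ and $r_j\to0$ such that
$$\mu(B(x_0,r_j))\ge cr_j^n,\qquad\mu(B(x_0,r)\setminus F)=o(r^n)\ \text{ as }r\to0 .$$
Enlarge $M$ so that $M\ge1/c$, and take $\theta=1/4$. For large $j$, Proposition 4 applies after rescaling about $(x_0,r_j)$.

It gives $x\in F$ with $\mathcal N(x)<\infty$. Since $\rho(x)=0$, this point is $e$-flat at all small scales, for a single $e$. So every $y\ne x$ near $x$ with $(y-x)\cdot e\ge|y-x|/2$ is free. Free points lie outside $F_0$, and in the ADR case they lie in $\Omega$. This contradicts the choice of $F$. ∎

### Proof of Theorem 1

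Fix an open truncated cone $\Gamma$ with vertex $0$. The set of $x\in F_0$ for which $x+\Gamma$ misses $F_0$ is locally contained in a Lipschitz graph. Countably many cones $\Gamma$ suffice, so the set $F_0$ in Lemma 13 is rectifiable.

Applying this to subsets of $E$, we see that $E$ has no purely unrectifiable subset of positive measure. This is the first assertion. The second follows by applying the first to $\{x\in E:d\omega_L/d\mathcal H^n>0\}$. ∎

### Proof of Theorem 2

We have $\mathfrak m\le C\mathfrak m'$. By (6.1) and Fubini's theorem, (SD) holds $\sigma$-a.e. If $\sigma|_E\ll\omega_L$, then Lemma 13 shows that the Borel set of points of $E$ that are not vertices of cones in $\Omega$ is null.

The converse is a standard sawtooth argument. Let $S$ be a Borel set of vertices with $\sigma(S)>0$. We must show that $\omega_L(S)>0$. The measure $\mathfrak m'$ has finite upper $n$-density $\mathcal H^n$-a.e. So, shrinking $S$, we may assume that $S$ is compact and of small diameter, that its cones are translates of one cone, and that $\mathfrak m'(B(x,r))\le Cr^n$ for $x\in S$ and $r\le1$.

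Take the union of narrower cones with vertices in $S$, and cut it by a hyperplane orthogonal to their axis. This gives a bounded Lipschitz domain $D\subset\Omega$ with $S\subset\partial D$ and $\delta_\Omega\approx\operatorname{dist}(\cdot,S)$ on $\overline D$. The growth bound for $\mathfrak m'$ gives $|\nabla A|\le C/\delta_\Omega$ in $D$.

The measure $(\sup_{B(y,\delta_D(y)/2)}|\nabla A|)^2\delta_D(y)\,dy$ is a Carleson measure in $D$. Indeed, on a ball $B(z,r)$ with $z\in\partial D$, use the growth bound if $r\ge\delta_\Omega(z)/2$, and the pointwise bound otherwise. By the theorem of Kenig and Pipher [KP], the elliptic measure of $D$ is then $A_\infty$ with respect to surface measure. The maximum principle gives $\omega_L(S)\ge\omega_{L,D}(S)>0$ for poles in $D$. ∎

### Proof of Theorem 3

We use dyadic cubes $Q\subset\partial\Omega$, with centres $x_Q$ and lengths $\ell(Q)$. A family of cubes *packs* if, for every cube $Q_0$, the total measure of its members inside $Q_0$ is at most $C\sigma(Q_0)$. We need two published results.

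**Corona decomposition** [CHM, Theorems 1.1 and 1.9]. Under either hypothesis, the cubes split into a family that packs and disjoint trees whose tops pack. (A tree contains every cube between any of its members and its top.) For each tree $\mathcal T$, with top $T$, there are a pole $p$ with $\delta_\Omega(p)\ge c\ell(T)$ and a multiple $\mu$ of $\omega_L^p$ such that
$$\mu(Q)\approx\sigma(Q),\qquad\mu(B(x,r))\le Cr^n\qquad\big(x\in Q\in\mathcal T,\ \ \ell(Q)\le r\le c\ell(T)\big).$$

**Weak half-space approximation** [HLMN]. Call $Q$ *$\epsilon$-flat* if there is a half-space $H_Q$ with $\operatorname{dist}(Q,\partial H_Q)\le\ell(Q)$ such that, inside $B(x_Q,\epsilon^{-2}\ell(Q))$, the set $H_Q$ misses $\partial\Omega$ and every point of $\partial H_Q$ is within $\epsilon\ell(Q)$ of $\partial\Omega$. If the non-flat cubes pack for every small $\epsilon$, then $\partial\Omega$ is uniformly rectifiable.

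Fix $\epsilon$ and a tree $\mathcal T$. It suffices to show that the non-flat cubes of $\mathcal T$ pack, with a constant independent of $\mathcal T$.

Let $u$ be the multiple of the Green function with pole $p$, extended by zero, for which $\operatorname{div}A^T\nabla u=\mu$ away from $p$. Bourgain's estimate and the maximum principle give the standard bound $\sup_{B(x,r)}u\le Cr^{1-n}\mu(B(x,Cr))$. Hence
$$\sup\nolimits_{B(x,r)}u\le Cr\qquad\big(x\in Q\in\mathcal T,\ \ \ell(Q)\le r\le c\ell(T)\big).\tag{6.2}$$
Take $M$ large and $\kappa$ small in terms of the structural constants. Put $\theta=\epsilon^3/6$, and let $N$ be given by Proposition 4. Set $a_Q=\alpha_{CN}(x_Q,C\ell(Q))$, with $C$ a large structural constant. By (6.1),
$$\sum_{Q\subset Q_0}a_Q^2\sigma(Q)\le C_N\sigma(Q_0)\qquad\text{for every cube }Q_0 .$$

Fix $Q_0\in\mathcal T$. Let $\mathcal G_j$ be the $j$-th generation of non-flat cubes of $\mathcal T$ inside $Q_0$, and let $E_j$ be its union. We claim that
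$$\sigma(E_{1+Il})\le\tfrac12\sigma(Q_0)\tag{6.3}$$
if first $l$ and then $I$ are chosen large, independently of $\mathcal T$ and $Q_0$. Iterating (6.3) bounds $\sum_j\sigma(E_j)$ by $C\sigma(Q_0)$, which proves the theorem.

Suppose (6.3) fails. For $P\in\mathcal G_j$ and $P'\in\mathcal G_{j+l}$ with $P'\subset P$, put $s(P')=\sum_{P'\subset Q\subset P}a_Q^2$. Let
$$b(P)=(\mu+\sigma)(P\setminus E_{j+l})+\sum_{P'}s(P')\sigma(P').$$
Sum over $P\in\mathcal G_j$ and $j=1,1+l,\dots,1+(I-1)l$. This gives $\sum b(P)\le C_N\sigma(Q_0)$, while $\sum\sigma(P)\ge I\sigma(Q_0)/2$. So some $P$ has $b(P)\le C_N\sigma(P)/I$.

By Chebyshev's inequality and $\mu(P')\approx\sigma(P')$, there is a finite family $\mathcal P$ of such cubes $P'\subset P$ with
$$s(P')\le I^{-1/2},\qquad(\mu+\sigma)\Big(P\setminus\bigcup\mathcal P\Big)\le C_NI^{-1/2}\sigma(P).$$
Define
$$F=\bigcup_{P'\in\mathcal P}\overline{P'},\qquad\rho(y)=\min_{P'\in\mathcal P}\big(\operatorname{dist}(y,P')+\ell(P')\big),\qquad r_0=\frac{c\,\ell(P)}N,$$
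with $c$ a small structural constant. For large $I$ there is $x_0\in\bigcup\mathcal P$ with $|x_0-x_P|<r_0$. Then $G=B(x_0,Nr_0)$ satisfies $G\cap\partial\Omega\subset P$. We check the hypotheses of Proposition 4, rescaled about $(x_0,r_0)$.

* By (6.2), $u\le M\rho$ in $G$.
* For large $l$, the ball $B(x_0,r_0)$ contains a cube of $\mathcal T$ of comparable size. So $\mu(B(x_0,r_0))\ge r_0^n/M$.
* For large $I$, $\mu(G\setminus F)\le r_0^n/N$.
* Let $x\in F$, and let $P'$ attain $\rho(x)$. If $\rho(x)\le r\le Nr_0$, then $\alpha_N(x,r)\le a_Q$ for the cube $Q\supset P'$ with $\ell(Q)\le r<2\ell(Q)$. So the integral in Proposition 4 is at most $s(P')$, which is at most $1/N$ for large $I$.

We obtain a point $x\in\overline{P'}$, for some $P'\in\mathcal P$, with $\mathcal N(x)\le N$ in the rescaled configuration.

Let $P'\subset Q\subset P$, and put $r=3\epsilon^{-2}\ell(Q)$. Then $r>\rho(x)$, and $r\le r_0$ except for at most $C\log(N/\epsilon)$ of these cubes. If $r\le r_0$ and $x$ is $e$-flat at scale $r$, then $Q$ is $\epsilon$-flat, with $H_Q=\{(y-x)\cdot e>\theta r\}$. This is because free points lie in $\Omega$ and $F\subset\partial\Omega$.

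So at most $2N+C\log(N/\epsilon)$ cubes between $P'$ and $P$ are non-flat. By construction there are $l+1$ of them. For large $l$ this is a contradiction, and (6.3) follows. ∎

## References

[AAM] M. Akman, J. Azzam, M. Mourgoglou, *Absolute continuity of harmonic measure for domains with lower regular boundaries*, arXiv:1605.07291.

[ABHM] M. Akman, M. Badger, S. Hofmann, J. M. Martell, *Rectifiability and elliptic measures on 1-sided NTA domains with Ahlfors–David regular boundaries*, arXiv:1507.02039.

[ABoHM] M. Akman, S. Bortz, S. Hofmann, J. M. Martell, *Rectifiability, interior approximation and harmonic measure*, Ark. Mat. 57 (2019).

[AC] H. W. Alt, L. Caffarelli, *Existence and regularity for a minimum problem with free boundary*, J. Reine Angew. Math. 325 (1981).

[AGMT] J. Azzam, J. Garnett, M. Mourgoglou, X. Tolsa, *Uniform rectifiability, elliptic measure, square functions, and ε-approximability via an ACF monotonicity formula*, Int. Math. Res. Not. (2023).

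[AHM+] J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, A. Volberg, *Rectifiability of harmonic measure*, Geom. Funct. Anal. 26 (2016).

[AM] J. Azzam, M. Mourgoglou, *Tangent measures of elliptic harmonic measure and applications*, arXiv:1708.03571.

[CHM] M. Cao, P. Hidalgo-Palencia, J. M. Martell, *Carleson measure estimates, corona decompositions, and perturbation of elliptic operators without connectivity*, Math. Ann. (2024); numbering as in arXiv:2202.06363.

[CMO] M. Cao, J. M. Martell, A. Olivo, *Elliptic measures and square function estimates on 1-sided chord-arc domains*, arXiv:2007.06992.

[CS] L. Caffarelli, S. Salsa, *A Geometric Approach to Free Boundary Problems*, AMS, 2005.

[DLM] G. David, L. Li, S. Mayboroda, *Carleson measure estimates for the Green function*, Arch. Ration. Mech. Anal. 243 (2022).

[DS] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).

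[FJK] E. Fabes, D. Jerison, C. Kenig, *Necessary and sufficient conditions for absolute continuity of elliptic-harmonic measure*, Ann. of Math. 119 (1984).

[GMT] J. Garnett, M. Mourgoglou, X. Tolsa, *Uniform rectifiability from Carleson measure estimates and ε-approximability of bounded harmonic functions*, Duke Math. J. 167 (2018).

[HLMN] S. Hofmann, P. Le, J. M. Martell, K. Nyström, *The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability*, Anal. PDE 10 (2017), 513–558.

[HMM] S. Hofmann, J. M. Martell, S. Mayboroda, *Transference of scale-invariant estimates from Lipschitz to non-tangentially accessible to uniformly rectifiable domains*, arXiv:1904.13116.

[HMMTZ] S. Hofmann, J. M. Martell, S. Mayboroda, T. Toro, Z. Zhao, *Uniform rectifiability and elliptic operators satisfying a Carleson measure condition*, Geom. Funct. Anal. 31 (2021).

[KP] C. Kenig, J. Pipher, *The Dirichlet problem for elliptic equations with drift terms*, Publ. Mat. 45 (2001).

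[LV] J. Lewis, A. Vogel, *Symmetry theorems and uniform rectifiability*, Bound. Value Probl. (2007).

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[MMP] A. Merlo, M. Mourgoglou, C. Puliatti, *Layer potentials for elliptic operators with DMO-type coefficients: big pieces $Tb$ theorem, quantitative rectifiability, and free boundary problems*, arXiv:2505.23478.

[MT] M. Mourgoglou, X. Tolsa, *Harmonic measure and Riesz transform in uniform and general domains*, J. Reine Angew. Math. 758 (2020).

[PPT] L. Prat, C. Puliatti, X. Tolsa, *$L^2$-boundedness of gradients of single layer potentials and uniform rectifiability*, Anal. PDE 14 (2021).

[TZ] T. Toro, Z. Zhao, *Boundary rectifiability and elliptic operators with $W^{1,1}$ coefficients*, arXiv:1708.00539.
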